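# Cubulated hyperbolic groups map onto all finite simple groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-elementary cubulated hyperbolic group maps onto every finite simple group of sufficiently large rank, and onto $\mathrm{SL}_n(\mathbb Z)$ for all large $n$. If the group has no non-trivial finite normal subgroup, these quotients separate quasiconvex subgroups of infinite index. This answers a question of Caprace, extends Higman's conjecture from Fuchsian groups to 3-manifold groups, and proves the existence form of a conjecture of Liebeck and Shalev.

## 1. Introduction

### Previous results

Higman conjectured that every finitely generated non-elementary Fuchsian group maps onto $\mathrm{Alt}(n)$ for all large $n$. After work of Conder [Co], this was proved by Everitt [Ev]. Liebeck and Shalev [LS1] gave a second proof that includes non-oriented groups.

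Liebeck and Shalev [LS2] conjectured that a random homomorphism from a Fuchsian group to a finite simple classical group of large rank is onto. In particular, epimorphisms should exist. They proved the conjecture in oriented genus at least 2. Liebeck, Shalev and Tiep [LST] proved further cases, which restrict the field and exclude triangle groups. Larsen, Lubotzky and Marion [LLM] found quotients of triangle groups over suitable fields. The $(2,3,7)$ triangle group maps onto $\mathrm{SL}_n(q)$ and $\mathrm{SL}_n(\mathbb Z)$ for $n\ge287$ [LTW], and onto most other classical groups of large rank [LT].

Long and Reid [LR] proved that hyperbolic 3-manifold groups are residually simple, using quotients of type $\mathrm{PSL}_2$. Separability in alternating quotients was proved by Wilton [Wil] for free groups. Buran [Bu] proved it for surface groups and for irreducible right-angled Artin and Coxeter groups, with a few exceptions.

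Caprace [Ca, Problem 5.19(i)] asked whether every non-elementary virtually special hyperbolic group without non-trivial finite normal subgroups is fully residually finite simple, or even fully residually alternating.

### New results

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. For hyperbolic groups this is equivalent to being virtually compact special, and it passes to finite-index overgroups ([Ag], [Wi, Lemma 7.14]).

Let $\mathcal S_n$ consist of $\mathrm{Alt}(n)$, $\mathrm{SL}_n(\mathbb Z)$, and the simple groups $\mathrm{PSL}_n(q)$, $\mathrm{PSU}_n(q)$, $\mathrm{PSp}_n(q)$, $\mathrm P\Omega^\epsilon_n(q)$, for all prime powers $q$.

**Theorem A.** *Let $\Gamma$ be a non-elementary cubulated hyperbolic group.*

1. *For all sufficiently large $n$, $\Gamma$ maps onto every group in $\mathcal S_n$.*
2. *Suppose that $\Gamma$ has no non-trivial finite normal subgroup. Let $P\le\Gamma$ be quasiconvex of infinite index and let $T\subset\Gamma\setminus P$ be finite. For all sufficiently large $n$ and every $S\in\mathcal S_n$, there is an epimorphism $f:\Gamma\to S$ with $f(T)\cap f(P)=\emptyset$.*

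The bound on $n$ is independent of $q$. The case $P=1$ answers both parts of Caprace's question, with "virtually special" in its usual compact sense.

**Corollary B.** *Each of the following maps onto every group in $\mathcal S_n$ for all large $n$:*

1. *a finitely generated non-elementary Fuchsian group;*
2. *a lattice in $\mathrm{Isom}(\mathbb H^3)$;*
3. *the fundamental group of a compact orientable 3-manifold with empty or toroidal boundary, unless it is virtually solvable. This includes the group of every non-trivial knot.*

Part 1 is the existence form of the Liebeck–Shalev conjecture. We do not prove its probabilistic form.

### Method

Friedl and Heusener [FH] construct large families of representations of a knot group by inducing from a finite-index subgroup that maps onto a free group. We start from this idea. Induced representations are imprimitive, and their degrees are multiples of the index. We remove both restrictions by bending along a hyperplane at boundedly many coordinates. The freedom supplied by the free group then forces the image to be everything.

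Bending is due to Thurston and Johnson–Millson [JM]. Our handles generalize those in the coset diagrams of Higman, Conder and Everitt, which were used for matrix groups in [LTW]. Lemma 4 is a ping-pong argument in the style of Gitik [Gi]; related statements appear in [AG, HMO].

## 2. Handles and bending

Until the end of the proof of Theorem A(2), fix $\Gamma,P,T$ as in that statement. Let $X$ be a CAT(0) cube complex on which $\Gamma$ acts properly and cocompactly. We measure distances in its 1-skeleton, which is $\delta$-hyperbolic, and write $(v|w)_o$ for the Gromov product.

We use the following facts. Facts (H2), (H3) and (H5) are standard hyperbolic geometry; for (H5) see [CDP, Chapter 3].

* **(H1)** Quasiconvex subgroups of $\Gamma$ are finitely generated and separable [Ag, HW].
* **(H2)** The boundary $\partial X$ is compact and perfect. The limit set of a quasiconvex subgroup of infinite index is nowhere dense.
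* **(H3)** If $N$ has finite index, the fixed pairs of loxodromic elements of $N$ are dense in $(\partial X)^2$. Consequently, for any $\xi,\eta\in\partial X$, every coset of $N$ contains a sequence $g_n$ with $g_no\to\xi$ and $g_n^{-1}o\to\eta$, where $o$ is any vertex.
* **(H4)** The fixed set in $\partial X$ of each $\gamma\ne1$ is nowhere dense.
* **(H5)** For each $\kappa$ there are $\ell_0,\mu,R_0$ with the following property. If every subpath of length at most $\ell_0$ of a path is a $(1,\kappa)$-quasigeodesic, then the path is a $(\mu,\mu)$-quasigeodesic. It is within Hausdorff distance $R_0$ of any geodesic with the same endpoints.

To see (H4), note that the boundary action is faithful and triples have finite stabilizers. So some finite subset of $\partial X$ has trivial pointwise stabilizer. By (H3) and north–south dynamics, every non-empty open set contains a translate of this subset.

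There are a hyperplane $H$, with halfspaces $H^\pm$, and an element $g\in\Gamma$ such that $gH^+\subsetneq H^+$. Indeed, take a hyperplane crossed by the axis of an infinite-order element, and pass to a power [CS, §2]. The open sets
$$U^\pm=\partial X\setminus\overline{H^\mp}$$
are non-empty, since each contains a fixed point of $g$. Fix adjacent vertices $o\in H^-$ and $o'\in H^+$. Put
$$Q=\mathrm{Stab}(H^+),\qquad C=\{g\in\Gamma\setminus Q: gH\cap H\ne\emptyset\}.$$
The group $Q$ has infinite index and acts cocompactly on $H$. Hence $Q$ is quasiconvex and $C$ is a finite union of double cosets of $Q$.

**Definition.** A *handle set* in a $\Gamma$-set $\Delta$ is a finite set $E$ of $Q$-fixed points such that $gE\cap E=\emptyset$ for all $g\in C$. Its elements are *handles*.

An edge $\epsilon$ of $X$ is *marked at* $x\in\Delta$ if $\epsilon$ is dual to $gH$ and $x=ge$, for some $g\in\Gamma$ and $e\in E$. In that case $e$ and $gQ$ are unique. If $\epsilon$ is oriented, its *label at $x$* is $e$ when it enters $gH^+$ and $e^{-1}$ when it leaves. Each edge is marked at no more than $2|E|$ points.

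### Bending

Let $\rho:\Gamma\to L$ be a homomorphism. Let $z\in L$ commute with $\rho(Q)$ and with $\rho(g)z\rho(g)^{-1}$ for all $g\in C$. For an oriented edge $\epsilon$ put
$$\zeta(\epsilon)=\prod\rho(g)z^{\pm1}\rho(g)^{-1}.$$
The product is over the at most two cosets $gQ$ with $gH$ dual to $\epsilon$. The sign is positive when $\epsilon$ enters $gH^+$.

**Lemma 1.** *The ordered product $\zeta(v,v')$ along an edge path from $v$ to $v'$ depends only on its endpoints. For each vertex $v$, the map $\gamma\mapsto\zeta(v,\gamma v)\rho(\gamma)$ is a homomorphism. Its image $G_v$ satisfies*
$$G_{gv}=\rho(g)G_v\rho(g)^{-1},\qquad G_v=\zeta(v,v')G_{v'}\zeta(v,v')^{-1}.\tag{1}$$

*Proof.* Reversing an edge inverts its value. Parallel sides of a square have equal values, and adjacent sides have commuting values. Since $X$ is simply connected, the product depends only on the endpoints. The other statements follow from $\zeta(v,v')\zeta(v',v'')=\zeta(v,v'')$ and $\zeta(gv,gv')=\rho(g)\zeta(v,v')\rho(g)^{-1}$. ∎

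Write $\rho^z(\gamma)=\zeta(o,\gamma o)\rho(\gamma)$. The hypotheses on $z$ hold whenever $\rho$ is a permutation representation and $z$ is supported on a handle set.

**Lemma 2.** *If $E$ is a handle set for a permutation action $\rho$, and $z$ is a permutation supported on $E$, then $E$ is a handle set for $\rho^z$.*

*Proof.* If $\epsilon$ is dual to a hyperplane crossing $gH$, then $\zeta(\epsilon)$ fixes $\rho(g)E$ pointwise. If $\epsilon$ is dual to $gH$, then $\zeta(\epsilon)$ preserves $\rho(g)E$.

For $q\in Q$, every hyperplane separating $o$ from $qo$ crosses $H$. So $\rho^z(q)$ fixes $E$ pointwise. For $g\in C$, choose a vertex $v$ in the carriers of both $H$ and $gH$. Then $\rho^z(g)E=\zeta(o,v)\rho(g)E$, which is disjoint from $\zeta(o,v)E=E$. ∎

### The induced representation

Let $E\subset\Delta$ be a handle set and let $F$ be the free group on $E$. Let $c(\gamma)_x\in F$ be the product of the labels at $x$ along a path from $o$ to $\gamma o$. Apply Lemma 1 in $F\wr\mathrm{Sym}(\Delta)$, with $z$ having coordinate $e$ at each $e\in E$ and $1$ elsewhere. It shows that $c$ is well defined and that
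$$c(\gamma\gamma')_x=c(\gamma)_x\,c(\gamma')_{\gamma^{-1}x}.\tag{2}$$
Each $c(\gamma)$ has finite support. The formula $\phi_x(\gamma)=c(\gamma)_x$ defines a homomorphism from the stabilizer $\Gamma_x$ to $F$. When $\Delta$ is transitive, the map to the wreath product is the one induced from $\phi_x$.

A handle $e$ is *looped* if, for some $\gamma\in\Gamma_e$, there is a path from $o'$ to $\gamma o$ with no edge marked at $e$. Let $\mathcal Y$ be the graph $X^{(1)}\times\Delta$ with every edge $(\epsilon,x)$ removed for which $\epsilon$ is marked at $x$.

**Lemma 3.** *Suppose that $\Delta$ is transitive and all handles in $E$ are looped. Then $\Gamma$ is transitive on the components of $\mathcal Y$. For every $x\in\Delta$ and $e\in E$, there are $\gamma\in\Gamma_x$ and a path from $o$ to $\gamma o$ with exactly one edge marked at $x$, and that edge has label $e$.*

*Proof.* Every removed edge is a translate of some $(\epsilon,e)$ with $\epsilon$ dual to $H$. Edges dual to hyperplanes crossing $H$ are not marked at $e$. So the endpoints of $(\epsilon,e)$ are joined in $\mathcal Y$ to $(o,e)$ and $(o',e)$. Since $e$ is looped, their components are $\Gamma$-translates. The first claim follows.

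For the second, join $(o,x)$ in $\mathcal Y$ to a translate $g(o,e)$. Cross the edge to $g(o',e)$, and continue in $\mathcal Y$ to a translate $\gamma(o,x)$. The second coordinate never changes, so $\gamma x=x$. ∎

## 3. Gluing $\Gamma$-sets

A $\Gamma$-set $\Delta$ is *tame* if it has finitely many orbits and all stabilizers are quasiconvex of infinite index. Call $(\xi^+,\xi^-)\in(\partial X)^2$ *generic* for $\Delta$ if the two points have trivial stabilizers, lie in different $\Gamma$-orbits, and lie outside the limit sets of all $\Gamma_p$, $p\in\Delta$. Generic pairs are dense by (H2), (H4) and Baire's theorem.

**Lemma 4.** *Let $\Delta$ be tame, let $x^+,x^-\in\Delta$, and let $(\xi^+,\xi^-)$ be generic. Suppose $g_n^{\pm1}o\to\xi^\pm$, and choose geodesics $[o,g_no]$. Let $\pi_n:\Delta\to\Delta_n$ be the quotient by the invariant equivalence relation generated by $x^+\sim g_nx^-$. For any finite $D\subset\Delta$ and any $R\geq0$, the following hold for all large $n$.*

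* *(a) $\Delta_n$ is tame and $\pi_n$ is injective on $D$.*
* *(b) $g_n\pi_n(D)\cap\pi_n(D)\subset\{\pi_n(x^+)\}$.*
* *(c) If $p\in D$, $\pi_n(\gamma p)=\pi_n(x^+)$ and $d(\gamma o,[o,g_no])\le R$, then $\gamma p\in\{x^+,g_nx^-\}$.*

*Proof.* Enlarge $D$ so that it contains $x^\pm$ and meets every orbit. Put $Y_p=\{\gamma o:p\in\gamma D\}$. This is a non-empty finite union of $\Gamma_p$-orbits, and $Y_{\gamma p}=\gamma Y_p$. So the sets $Y_p$ are uniformly quasiconvex. Also $o\in Y_p$ for all $p\in D$.

Form a graph $\mathcal G_n$ on $\Delta$ with one edge from $\gamma x^+$ to $\gamma g_nx^-$ for each $\gamma\in\Gamma$. Its components are the fibres of $\pi_n$. Call $\gamma[o,g_no]$ the *bridge* of this edge. Its length $\ell_n$ tends to infinity. The half-edges at $p$ correspond to the pairs $(\gamma,\pm)$ with $\gamma x^\pm=p$. Such a half-edge has *foot* $\gamma o\in Y_p$ and *tip* $\gamma g_n^{\pm1}o$.

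*Two estimates.* We claim that there is $\kappa$, independent of large $n$, such that for a half-edge at $p$ with foot $b$ and tip $\tau$,
$$(v|\tau)_b\le\kappa\quad(v\in Y_p),\qquad(\tau'|\tau)_b\le\kappa.\tag{3}$$
Here $\tau'$ is the tip of any other half-edge at $p$.

Translate the first half-edge to $(1,\pm)$, so that $b=o$. Since $\xi^\pm$ is not a limit point of $Y_p$, the first estimate holds with some constant $\kappa_1$. For the same reason we may assume that
$$(v|g_n^{\pm1}o)_o\le\kappa_1\quad\text{for all }p\in D,\ v\in Y_p.\tag{4}$$

Let the other half-edge be $(\gamma',\pm)$, with either sign, and let $b'=\gamma'o$. If $d(o,b')>2\kappa_1+\delta$, then
$$(b'|\tau')_o=d(o,b')-(o|\tau')_{b'}>\kappa_1+\delta.$$
As $(b'|\tau)_o\le\kappa_1$, hyperbolicity gives $(\tau'|\tau)_o\le\kappa_1+\delta$. Otherwise $\gamma'$ lies in a fixed finite set. For each such half-edge, $\tau$ and $\tau'$ converge to distinct boundary points by genericity, so their Gromov product is bounded. This proves (3).

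*Broken geodesics.* Take a non-backtracking path of positive length from $p$ to $p'$ in $\mathcal G_n$, and points $v\in Y_p$, $v'\in Y_{p'}$. Join $v$ to $v'$ by the successive bridges, with geodesic connectors before, between and after them.

By (3), the length of each bridge–connector–bridge subpath exceeds the distance between its ends by at most $4\kappa$. The same holds for an end connector together with its adjacent bridge. Every subpath of length at most $\ell_n$ lies in one of these pieces. By (H5), for large $n$ these *broken geodesics* are $(\mu,\mu)$-quasigeodesics and are $R_0$-close to geodesics, with $\mu,R_0$ independent of $n$.

*(a)* We obtain $d(Y_p,Y_{p'})\ge\ell_n/\mu-\mu>0$. Hence $\mathcal G_n$ is a forest and $\pi_n$ is injective on $D$.

Fix $p\in D$ and let $Z$ be the union of the sets $Y_{p'}$ over its component. The broken geodesics lie in a bounded neighbourhood of $Z$, so $Z$ is quasiconvex. Moreover $Z=\{\gamma o:\pi_n(p)\in\gamma\pi_n(D)\}$ is a finite union of orbits of the stabilizer of $\pi_n(p)$. This stabilizer is therefore quasiconvex.

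To see that it has infinite index, fix in advance a point $\theta\in\partial X$ outside $\Gamma\xi^\pm$ and outside the limit set of $Y_p$. Let $w$ lie on a ray from $o$ to $\theta$. The proof of (3) also applies to an extra half-edge at $p$ with foot $o$ and tip $w$. So, when $n$ is large and $d(o,w)\ge\ell_n$, the path from $w$ through $o$ to any point of $Z$ is a uniform quasigeodesic. Thus $d(w,Z)\to\infty$ as $w\to\theta$, and the index is infinite.

*(b)* Suppose $\pi_n(p)=\pi_n(g_np')$ with $p,p'\in D$. By (4) we have $g_no\notin Y_p$, so $p\ne g_np'$. Consider the broken geodesic from $o\in Y_p$ to $g_no\in Y_{g_np'}$. Let $(\gamma,\pm)$ be its first half-edge. Its foot and its tip $\tau$ are within $R_0$ of $[o,g_no]$.

By (4), $d(o,\gamma o)\le\kappa_1+R_0$, so $\gamma$ lies in a fixed finite set. Also $(\tau|g_no)_o\ge d(o,\tau)-R_0\to\infty$. For large $n$ this forces $\gamma\xi^\pm=\xi^+$. By genericity the half-edge is $(1,+)$, so $p=x^+$.

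*(c)* If the conclusion fails, there is a non-backtracking path of length at least two that starts with the edge between $x^+$ and $g_nx^-$, in one of its orientations, and ends at $\gamma p$. Its broken geodesic ending at $\gamma o\in Y_{\gamma p}$ contains a whole bridge after $[o,g_no]$. Hence $d(\gamma o,[o,g_no])\ge\ell_n/\mu-\mu>R$. ∎

**Persistence.** Since $C$ is a finite union of double cosets, a finite set of $Q$-fixed points is a handle set exactly when finitely many inequalities $ge\ne e'$ hold. A finite path is marked at only finitely many points. Therefore an equivariant quotient that is injective on a large enough finite set preserves a given handle set, any finite list of inequalities, and the labels along finitely many given paths. In particular it preserves loopedness and finitely many given functions $c(\gamma)$.

Lemma 4 provides such quotients. By (H1), a transitive tame set also has *finite* quotients of this kind. Below, each quotient is chosen to preserve all data already constructed, and points keep their names.

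## 4. An induced representation with an isolated coordinate

**Proposition 5.** *There are a finite transitive $\Gamma$-set $\Delta$, a set $E=\{a,b,r,s,t,e_0\}$ of six looped handles forming a handle set, and points $x_0,x_1\in\Delta$ with these properties.*

* *(i) Some $\gamma_0\in\Gamma$ acts trivially on $\Delta$ and has $c(\gamma_0)_x=1$ for all $x\ne x_0$, while $c(\gamma_0)_{x_0}$ is a non-trivial word $w(a,b)$.*
* *(ii) $P$ fixes $x_1$, and no element of $T$ does. For each $\gamma$ in $T$ or in a fixed finite generating set of $P$, some path from $o$ to $\gamma o$ has no edge marked at $\gamma x_1$.*

*Proof.* **Step 1: one looped handle.** The point $e=Q$ is a handle in $\Gamma/Q$. Apply Lemma 4 with $x^\pm=e$ and $\xi^\pm\in U^\pm$. For large $n$, both $o'$ and $g_no$ lie in $H^+\cap g_nH^-$. Choose $[o,g_no]$ to pass first through $o'$. The remaining segment $[o',g_no]$ crosses neither $H$ nor $g_nH$.

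Suppose that an edge of this segment is marked at $\pi_n(e)$. It is then dual to $\gamma H$, where $\pi_n(\gamma e)=\pi_n(e)$. After multiplying $\gamma$ on the right by an element of $Q$, the vertex $\gamma o$ is within a fixed distance of this edge. Lemma 4(c) gives $\gamma H\in\{H,g_nH\}$, a contradiction. Since $g_n$ fixes $\pi_n(e)$, this handle is looped.

**Step 2: construction of $\Delta$.** Take six disjoint copies of the set from Step 1, and name their handles $a,b,r,s,t,e_0$. Add the orbit $\Gamma/P$, with no handles, and put $x_1=P$. Property (ii) holds.

Merge the orbits of $a$ and $b$ using Lemma 4, and choose $x_0$ in the merged orbit. Write $\phi=\phi_{x_0}$. Lemma 3 gives $\alpha,\beta\in\Gamma_{x_0}$ with $\phi(\alpha)=a$ and $\phi(\beta)=b$. Let $D$ be the union of the supports of $c(\alpha)$ and $c(\beta)$ in the whole $\Gamma$-set.

Apply Lemma 4 with $x^\pm=x_0$. In the quotient, $u=g_n$ fixes $x_0$ and satisfies
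$$uD\cap D\subset\{x_0\}.\tag{5}$$
We have $\phi(u)\in\langle a,b\rangle$, because $a,b$ are the only elements of $E$ in this orbit.

Now merge all orbits using Lemma 4, and pass to a finite quotient $\Delta$. It remains to prove (i).

**Step 3: separating two coordinates.** Let $N$ be the kernel of the action on $\Delta$. Put
$$\Gamma_1=\phi^{-1}\langle a,b\rangle,\qquad N_1=N\cap\Gamma_1,\qquad K_x=N_1\cap\ker\phi_x.$$
By (2), $hK_xh^{-1}=K_{hx}$ for $h\in\Gamma_1$. Hence
$$B=\{x\in\Delta\setminus\{x_0\}:\phi(K_x)=1\}$$
is invariant under $\alpha,\beta,u$. We claim that $B$ is empty.

Suppose not. By (5), $|B\cap D|\le|B|/2$. Form a graph on $B$ with an edge from $x$ to $\alpha^{-1}x$ and an edge from $x$ to $\beta^{-1}x$ for each $x\in B\setminus D$. It has at least $|B|$ edges, so it contains a circuit, possibly of length one or two.

Reading the circuit gives a non-empty reduced word $v$ such that $\gamma=v(\alpha,\beta)$ fixes some $x\in B$. The cocycle is trivial on each edge of the graph, so (2) gives $\phi_x(\gamma)=1$. Some power $\gamma^k$, $k\ge1$, lies in $N$, and hence in $K_x$. But $\phi(\gamma^k)=v(a,b)^k\ne1$, contradicting $x\in B$.

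**Step 4: separating all coordinates.** The group $\phi(N_1)$ has finite index in $\langle a,b\rangle$, so it is a non-abelian free group. Two non-trivial normal subgroups of such a group have non-trivial commutator. For normal subgroups $K,K'$ of $N_1$ we have $\phi(K\cap K')\supset[\phi(K),\phi(K')]$. By Step 3 and induction,
$$\phi\Big(\bigcap_{x\ne x_0}K_x\Big)\ne1.$$
This proves (i). ∎

Fix this $\Delta$ and its kernel $N$ from now on.

**Lemma 6.** *There is a finite $\Gamma$-set $\Delta'$ that contains a handle and on which $N$ is transitive.*

*Proof.* Start with the handle $e\in\Gamma/Q$. For each coset of $N$ in turn, apply Lemma 4 with $x^\pm=e$ and with $g_n$ in that coset, using (H3). Then pass to a finite quotient. The stabilizer of $e$ maps onto $\Gamma/N$, so $N$ is transitive. ∎

## 5. The target groups

A *coloured set* is a finite set $I=I^1\sqcup I^2$. Given modules $A_1,A_2$, let $V_I$ be the direct sum of one copy of $A_i$ for each point of $I^i$. The sum is orthogonal when forms are present. A *type* is one of the following choices.

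| $A_1,\ A_2$ | $L(I)$ |
|---|---|
| both $\mathbb Z$ | $\mathrm{Alt}(I)$, as permutation matrices |
| both $\mathbb Z$, or both $\mathbb F_q$ | $\mathrm{SL}(V_I)$ |
| the same non-degenerate Hermitian line over $\mathbb F_{q^2}$ | $\mathrm{SU}(V_I)$ |
| the same symplectic plane over $\mathbb F_q$ | $\mathrm{Sp}(V_I)$ |
| the same non-degenerate quadratic line over $\mathbb F_q$, $q$ odd | $\Omega(V_I)$ |
| a hyperbolic and an anisotropic quadratic plane over $\mathbb F_q$ | $\Omega(V_I)$ |

In the last row the sign of the form is $(-1)^{|I^2|}$. Thus, for large $n$, every group in $\mathcal S_n$ is $L(I)$ or its quotient by scalars, for some type and some $I$ with $|I^1|,|I^2|\ge n/4-2$.

We only use sets with at least ten points. Then $L(I)$ is either a finite quasisimple group or $\mathrm{SL}_{|I|}(\mathbb Z)$. It is generated by two elements: see [St] for the classical groups, and use an elementary matrix and a signed cycle over $\mathbb Z$. It contains the block permutations in $\mathrm{Alt}(I^1)\times\mathrm{Alt}(I^2)$. For $I\subset I'$ we regard $L(I)$ as a subgroup of $L(I')$.

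Call $I$ *big* if it has at least ten points of each colour.

**Lemma 7.** *(a) If $I$ is big, every non-trivial element of $\mathrm{Alt}(I^1)$ normally generates $L(I)$.*

*(b) If $I,I'$ are intersecting big subsets of a coloured set, then $\langle L(I),L(I')\rangle=L(I\cup I')$.*

*Proof.* (a) This is immediate in the quasisimple cases. In $\mathrm{SL}_{|I|}(\mathbb Z)$ the normal closure contains $\mathrm{Alt}(I^1)$. Modulo this closure, the elementary matrices $E_{12},E_{23},E_{13}$ with indices in $I^1$ coincide. So $E_{13}=[E_{12},E_{23}]$ is trivial in the quotient, and its conjugates generate the group.

(b) First consider any two sets of size at least ten with $|I\cap I'|\ge5$. The conclusion is standard for alternating groups, where one common point suffices. For special linear groups it follows from commutators of elementary matrices.

In the other types, choose a hyperbolic pair $v,v'$ in $V_{I\cap I'}$, and put $W=\langle v,v'\rangle^\perp$. Let $R,R'$ be the unipotent radicals of the stabilizers of $\langle v\rangle,\langle v'\rangle$ in $L(I\cup I')$. The group $\langle R,R'\rangle$ is normalized by the common Levi subgroup, and hence by both of these maximal parabolic subgroups. It is therefore normal, and equals $L(I\cup I')$.

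Sending $g\in R$ to the $W$-component of $gv'$ is an epimorphism $R\to W$, whose kernel is supported on $\langle v,v'\rangle$. The corresponding radicals in $L(I)$ and $L(I')$ contain this kernel and map onto $W\cap V_I$ and $W\cap V_{I'}$. These spaces span $W$, so the two radicals generate $R$. The same holds for $R'$. This proves the case of five common points.

Now let $I,I'$ be big and share a point of colour $i$. The group $G=\langle L(I),L(I')\rangle$ contains $\mathrm{Alt}((I\cup I')^i)$. Choose a ten-point set $B\subset(I\cup I')^i$ meeting each of $I,I'$ in at least five points. An element of this alternating group moves $B$ into $I$, so $L(B)\le G$. Apply the first case to $I,B$ and then to $I\cup B,I'$. ∎

## 6. Bending the induced representation

**Proposition 8.** *Let $\Xi^1,\Xi^2$ be finite $\Gamma$-sets, and put $\Xi=\Xi^1\sqcup\Xi^2$. Assume that:*

* *$\Gamma$ acts on each $\Xi^i$ by even permutations;*
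* *each orbit of $\Xi$ contains a handle;*
* *no $\Gamma$-set with more than one point is a quotient both of $\Delta$ and of every orbit of $\Xi$.*

*There is $m_0$ such that, for all even $m_1,m_2\ge m_0$ and every type, there is an epimorphism $f:\Gamma\to L(\Theta)$, where*
$$|\Theta^i|=m_i|\Delta|+|\Xi^i|.$$
*Some submodule of $V_\Theta$ is stabilized by $f(P)$ and by no element of $f(T)$. In the alternating type, the action $f$ has a handle set with at least $m_1$ points.*

*Proof.* **Construction.** Put
$$J^i=\mathbb Z/m_i,\qquad J=J^1\sqcup J^2,\qquad\Theta^i=(\Delta\times J^i)\sqcup\Xi^i.$$
Call $J_x=\{x\}\times J$ the *line* over $x\in\Delta$. Let $\Gamma$ act trivially on $J$. Its action on each $\Theta^i$ is even, and so defines $\rho:\Gamma\to L(\Theta)$.

Choose handles $h_1,\dots,h_k$, one in each orbit of $\Xi$. Then
$$\widehat E=(E\times J)\cup\{h_1,\dots,h_k\}$$
is a handle set in $\Theta$. Let $\sigma$ be the product of the disjoint 3-cycles
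$$\big(h_\nu,\ (e_0,2\nu-1),\ (e_0,2\nu)\big),\qquad1\le\nu\le k,$$
where the residues are taken in the $J^i$ having the colour of $h_\nu$.

For $j\in J^i$, let $|j|$ be its cyclic distance from $0$. Give $j$ and all points $(x,j)$ the *height* $\max(0,|j|-2k)$. Give the points of $\Xi$ height $0$. Put $\ell=d(o,\gamma_0o)$, and let $J'\subset J$ consist of the points of height greater than $4\ell$.

For large $m_1,m_2$, the number of points of $\Theta$ of height at most $2\ell$ is a constant. Let $M$ be its factorial. Choose the following elements of $L(J)$:

* $\bar a,\bar b\in\mathrm{Alt}(J'\cap J^1)$ with $w(\bar a,\bar b)^M\ne1$;
* generators $\bar r,\bar s$ of $L(J')$;
* the permutation $\bar t:j\mapsto j+2$, which is even on each colour;
* $\bar e_0=1$.

The first choice is possible for large $m_1$, since free groups are residually finite and every finite group embeds in all large alternating groups. For large $m_1,m_2$, the translates of $J'$ by powers of $\bar t$ are big, meet $J'$, and cover $J$. So Lemma 7(b) gives
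$$\langle\bar r,\bar s,\bar t\rangle=L(J).\tag{6}$$
None of these lower bounds on $m_1,m_2$ depends on the type.

Let $z'$ act as $\bar e$ on $V_{J_e}$ for each $e\in E$, and trivially elsewhere. Put $z=z'\sigma$. It is supported on $\widehat E$, so Lemma 1 defines
$$f=\rho^z:\Gamma\to L(\Theta),$$
with image $G_o$. For each oriented edge we have $\zeta(\epsilon)=\lambda_\epsilon\sigma_\epsilon$, where:

* $\lambda_\epsilon$ acts as $\bar e^{\pm1}$ on $V_{J_x}$ if $\epsilon$ has label $e^{\pm1}$ at $x$, and trivially on all other summands;
* $\sigma_\epsilon$ is a product of disjoint colour-preserving 3-cycles on points of height $0$. Each has one point in $\Xi$ and two points on a single line with label $e_0^{\pm1}$.

**Step 1: an element supported on one line.** Using a geodesic from $o$ to $\gamma_0o$, write
$$f(\gamma_0)=\zeta(\epsilon_1)\cdots\zeta(\epsilon_\ell)\rho(\gamma_0).$$
The last factor fixes $\Delta\times J$ pointwise and permutes $\Xi$.

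Let $V_{>h}$ be the sum of the summands of height greater than $h$. For $2\le h\le2\ell$, each $\zeta(\epsilon)$ agrees with $\lambda_\epsilon$ on $V_{>h}$ and maps it into $V_{>h-2}$. Hence $f(\gamma_0)$ agrees on $V_{>2\ell}$ with $\lambda_{\epsilon_1}\cdots\lambda_{\epsilon_\ell}$. By Proposition 5(i), this product acts as the permutation $w(\bar a,\bar b)$ on $J_{x_0}$ and trivially elsewhere.

On the other hand, $\zeta(\epsilon)$ carries each summand of height at most $4\ell$ identically onto a summand of the same colour, raising the height by at most $2$. Thus $f(\gamma_0)$ carries each summand of height at most $2\ell$ identically onto another summand.

It follows that $f(\gamma_0)$ is a block permutation. It preserves the points of height greater than $2\ell$, and therefore also their complement. By the choice of $M$, the element $f(\gamma_0)^M$ is a non-trivial element of $\mathrm{Alt}(\{x_0\}\times J^1)$.

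**Step 2: the whole group of each line.** Call a big set $I\subset\Theta$ *full at $v$* if $L(I)\le G_v$.

By Lemma 3, $G_o$ contains elements that preserve $V_{J_{x_0}}$ and its coordinate complement, and act on $V_{J_{x_0}}$ as $\bar r,\bar s,\bar t$. By (6), $G_o\cap L(J_{x_0})$ is normal in $L(J_{x_0})$. Step 1 and Lemma 7(a) show that $J_{x_0}$ is full at $o$.

By (1), the set of pairs $(v,x)$ such that $J_x$ is full at $v$ is $\Gamma$-invariant. It is also a union of components of $\mathcal Y$, because $\zeta(\epsilon)$ centralizes $L(J_x)$ when $\epsilon$ is not marked at $x$. By Lemma 3, every line is full at every vertex.

**Step 3: surjectivity.** Write $p\approx_vp'$ if $p=p'$ or some set full at $v$ contains both points. By Lemma 7(b) this is an equivalence relation. Each line lies in one class.

Let $\epsilon$ go from $v$ to $v'$. Step 2 gives $\lambda_\epsilon\in G_v$, so (1) gives $G_{v'}=\sigma_\epsilon^{-1}G_v\sigma_\epsilon$. Consequently
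$$p\approx_{v'}p'\iff\sigma_\epsilon p\approx_v\sigma_\epsilon p'.\tag{7}$$
Write a 3-cycle of $\sigma_\epsilon$ as $p\mapsto p'\mapsto h\mapsto p$, with $p,p'$ on one line. Since $p\approx_{v'}p'$, equation (7) gives $p'\approx_vh$. Also $p\approx_vp'$. So $\sigma_\epsilon$ preserves every $\approx_v$-class, and (7) shows that $\approx_v$ and $\approx_{v'}$ coincide.

We therefore have one relation $\approx$, independent of the vertex. By (1) it is invariant under the original action $\rho$. The argument just given, applied to the edge $(o,o')$, shows that every $h_\nu$ is equivalent to a point on a line.

Thus the equivariant map $\Delta\to\Theta/{\approx}$ is onto. Its target is transitive, so it is also a quotient of every orbit of $\Xi$. By hypothesis it is a single point. Hence $\Theta$ is a union of sets full at $o$ with a common point, and Lemma 7(b) gives $G_o=L(\Theta)$.

**Step 4: the remaining claims.** For the elements $\gamma$ in Proposition 5(ii), $f(\gamma)$ maps $V_{J_{x_1}}$ onto $V_{J_{\gamma x_1}}$. So $V_{J_{x_1}}$ is the required submodule. In the alternating type, $\widehat E$ is a handle set for $f$ by Lemma 2. ∎

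## 7. Proof of Theorem A

We apply Proposition 8 twice. The first application supplies the sets needed to obtain every large degree in the second.

**Lemma 9.** *For each prime $p$ there is a finite transitive $\Gamma$-set $\Xi_p$, of size prime to $p$, that contains a handle and on which $\Gamma$ acts by even permutations.*

*Proof.* Take $\Xi^1=\Xi^2=\Delta'\sqcup\Delta'$, with $\Delta'$ from Lemma 6. The group $N$ acts both trivially and transitively on any common quotient of $\Delta$ and $\Delta'$. So Proposition 8 applies.

For all large even $m$, it gives an action of $\Gamma$ as $\mathrm{Alt}(n)$ on
$$n=2m|\Delta|+4|\Delta'|$$
points, with a handle set of size at least $m$. Let $k$ be the largest power of $p$ dividing $n$. Increasing $m$ by multiples of $2pk$ does not change $k$, so we may assume $m>k$.

Let $\Xi_p$ be the set of $k$-element subsets of these $n$ points. The action on $\Xi_p$ is transitive. It is even because $\mathrm{Alt}(n)$ is perfect. By Lucas' theorem,
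$$\binom nk\equiv n/k\not\equiv0\pmod p.$$
Any $k$-element subset of the handle set is fixed by $Q$ and moved by every element of $C$. It is therefore a handle in $\Xi_p$. ∎

*Proof of Theorem A(2).* Put $d=2|\Delta|$. The numbers $|\Xi_p|$, for primes $p\mid d$, generate $\mathbb Z/d$. So every residue modulo $d$ is represented by the size of a disjoint union containing between $1$ and $d$ copies of each such $\Xi_p$.

Any two of these finitely many unions satisfy the hypotheses of Proposition 8. Indeed, the size of a common quotient divides $|\Delta|$ and every $|\Xi_p|$ with $p\mid d$, so it equals $1$.

As $m_1,m_2$ range over large even integers, we obtain every pair $(|\Theta^1|,|\Theta^2|)$ of sufficiently large integers, for all types at once. By Section 5, this gives epimorphisms onto every group in $\mathcal S_n$ for all large $n$. Scalars stabilize every submodule, so the images of $T$ and $P$ remain disjoint after dividing by scalars. ∎

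*Proof of Theorem A(1).* Let $R$ be the maximal finite normal subgroup of $\Gamma$. Since $\Gamma$ is residually finite, a finite-index subgroup of $\Gamma$ embeds with finite index in $\Gamma/R$. Hence $\Gamma/R$ is non-elementary, hyperbolic and cubulated. Apply part (2) to it. ∎

## 8. Proof of Corollary B

In each case it suffices to find a non-elementary cubulated hyperbolic quotient.

**1.** These groups are virtually non-abelian free groups or virtually hyperbolic surface groups.

**2.** Cocompact lattices are cubulated, by Bergeron–Wise [BW] using the surfaces of Kahn and Markovic. A non-cocompact lattice is hyperbolic relative to its virtually abelian cusp groups and is virtually compact special [Wi, Chapter 17]. Killing sufficiently deep finite-index normal subgroups of the cusp groups gives a hyperbolic virtually compact special group ([Wi, Chapter 15], [Ei]).

This quotient can be taken non-elementary. Add two non-conjugate maximal elementary loxodromic subgroups to the peripheral structure, with trivial filling kernels. By Osin's filling theorem [Os], they survive in deep fillings as distinct infinite peripheral subgroups. Their intersection is finite, which is impossible in a virtually cyclic group.

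**3.** We use geometrization and the residual finiteness of 3-manifold groups [AFW]. Let $\Gamma$ be the fundamental group.

If $\Gamma$ is a non-trivial free product, it is not infinite dihedral. It therefore maps onto a free product of two finite groups of orders at least $2$ and $3$, which is virtually non-abelian free.

Otherwise we may take the manifold to be irreducible with incompressible boundary. The hyperbolic case is part 2. In the Seifert case, $\Gamma$ maps onto the group of a base orbifold of negative Euler characteristic, and part 1 applies.

In the remaining case $\Gamma$ acts on its non-trivial JSJ tree $\mathcal T$. All valences are at least $2$. Some valence is at least $3$, since otherwise $\Gamma$ would be virtually solvable. The abelian edge groups are separable [Ha]. So there is a finite-index normal subgroup $K$ such that the finite graph $K\backslash\mathcal T$ has the same two valence properties. Its fundamental group is a non-abelian free group.

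The subgroup $K_0$ generated by the vertex stabilizers in $K$ is normal in $\Gamma$, and $K/K_0\cong\pi_1(K\backslash\mathcal T)$. Thus $\Gamma/K_0$ is virtually non-abelian free. ∎

## References

* [Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
* [AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, EMS, 2015.
* [AG] P. Azuelos, D. Gaboriau, *Perfect kernel and dynamics: from Bass–Serre theory to hyperbolic groups*, arXiv, 2023.
* [BW] N. Bergeron, D. Wise, *A boundary criterion for cubulation*, Amer. J. Math. 134 (2012).
* [Bu] M. Buran, *Alternating quotients of right-angled Coxeter groups*, arXiv:1906.00857.
* [Ca] P.-E. Caprace, *Finite and infinite quotients of discrete and indiscrete groups*, arXiv:1709.05949.
* [CS] P.-E. Caprace, M. Sageev, *Rank rigidity for CAT(0) cube complexes*, Geom. Funct. Anal. 21 (2011).
* [Co] M. Conder, *Generators for alternating and symmetric groups*, J. London Math. Soc. 22 (1980).
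* [CDP] M. Coornaert, T. Delzant, A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441, 1990.
* [Ei] E. Einstein, *Hierarchies for relatively hyperbolic virtually special groups*, arXiv, 2019.
* [Ev] B. Everitt, *Alternating quotients of Fuchsian groups*, J. Algebra 223 (2000).
* [FH] S. Friedl, M. Heusener, *On high-dimensional representations of knot groups*, arXiv, 2016.
* [Gi] R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).
* [HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).
* [Ha] E. Hamilton, *Abelian subgroup separability of Haken 3-manifolds and closed hyperbolic $n$-orbifolds*, Proc. London Math. Soc. 83 (2001).
* [HMO] M. Hull, A. Minasyan, D. Osin, *Subgroup mixing and random walks in groups acting on hyperbolic spaces*, arXiv, 2024.
* [JM] D. Johnson, J. Millson, *Deformation spaces associated to compact hyperbolic manifolds*, Progr. Math. 67 (1987).
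* [LLM] M. Larsen, A. Lubotzky, C. Marion, *Deformation theory and finite simple quotients of triangle groups I*, arXiv:1301.2949.
* [LS1] M. Liebeck, A. Shalev, *Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks*, J. Algebra 276 (2004).
* [LS2] M. Liebeck, A. Shalev, *Fuchsian groups, finite simple groups and representation varieties*, Invent. Math. 159 (2005).
* [LST] M. Liebeck, A. Shalev, P. H. Tiep, *Character ratios, representation varieties and random generation of finite groups of Lie type*, arXiv:1807.08842.
* [LR] D. Long, A. Reid, *Simple quotients of hyperbolic 3-manifold groups*, Proc. Amer. Math. Soc. 126 (1998).
* [LT] A. Lucchini, M. C. Tamburini, *Classical groups of large rank as Hurwitz groups*, J. Algebra 219 (1999).
* [LTW] A. Lucchini, M. C. Tamburini, J. S. Wilson, *Hurwitz groups of large rank*, J. London Math. Soc. 61 (2000).
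* [Os] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).
* [St] R. Steinberg, *Generators for simple groups*, Canad. J. Math. 14 (1962).
* [Wil] H. Wilton, *Alternating quotients of free groups*, arXiv:1005.0015.
* [Wi] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Studies 209, 2021.
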